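\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\conv}{conv}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\bM}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}

\title{A volume bound for singularities on Fano fibrations}
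\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:X\to Z$ be a Fano contraction of relative dimension $r$ with generic fiber $F$, where $X$ is $\epsilon$-lc. We prove that the conjecture of M\textsuperscript{c}Kernan and Shokurov holds with $\delta=c(r)\epsilon^{r+1}/\vol(-K_F)$, with no toric assumption. Thus the order $\epsilon^{2^r}$, found by B.~Chen in the toric case, occurs only when the fiber has very large volume. When $\epsilon$ is small compared with the minimal log discrepancy of $F$, the best constant is asymptotically between $(\pi/4)^r$ and $1$, and it is $1$ for $r\le2$. We also give a fully explicit bound of the optimal order $\epsilon^{r+1}$ for polarized log Calabi--Yau fibrations.
\end{abstract}

\maketitle

\section{Introduction}

The ground field $\kk$ is algebraically closed of characteristic zero. When the minimal model program ends with a Fano contraction $f:X\to Z$, one would like to continue the argument on $Z$. For this one has to know how singular $Z$ can be.

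\begin{conj}[M\textsuperscript{c}Kernan]\label{conj}
For every $r\ge1$ and $0<\epsilon\le1$ there is $\delta>0$ with the following property. If $X\to Z$ is a contraction of relative dimension $r$ from an $\epsilon$-lc variety to a $\Q$-Gorenstein variety, and $-K_X$ is ample over $Z$, then $Z$ is $\delta$-lc.
\end{conj}

Birkar \cite{Bi23b} proved this conjecture, together with a stronger one of Shokurov which also bounds the multiplicities of the fibers. The toric case had been treated in \cite{AB14,BC21}; see also \cite{A22,BC24}.

For $r=1$, the optimal $\delta$ in Shokurov's conjecture was found by Han, Jiang and Luo \cite{HJL22} when $\epsilon=1$, and by B.~Chen \cite{Ch22} in general. It equals $\epsilon^2/2$ when $1/\epsilon$ is an integer. For toric contractions, Chen \cite{Ch23} obtained the value
\begin{equation}\label{chen}
\delta=\frac{\epsilon^{2^r}}{2^{2^r-1}\prod_{i=1}^r i^{2^i}}
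\end{equation}
and showed that the exponent $2^r$ cannot be lowered. He also reports toric bounds of Ambro which involve the $\alpha$-invariant of the fiber. Recently Bie, Du and Yu \cite{BDY26}, building on a projection method of Jiao \cite{Ji26}, obtained a relative discrepancy estimate of order $\epsilon^{2^r}$ outside the toric setting. They used it to prove that
\begin{equation}\label{bdy}
\vol(-K_F)\le C(r)\,\eta^{-(2^r-r-1)}
\end{equation}
for every $\eta$-lc Fano variety $F$ of dimension $r$ \cite[Theorem 1.1]{BDY26}.

We show that, for every Fano contraction, $1/\delta$ is bounded by a linear function of the volume of its own fiber. To state the constants, put
\[
\kappa_r=\frac{(r+1)!}{4^{r+1}}\,\inf_Q\ \vol(Q)\vol(Q^\circ),
\]
where $Q$ runs over the convex bodies in $\R^{r+1}$ with $Q=-Q$, and $Q^\circ$ is the polar body. We have $(\pi/4)^r\le\kappa_r\le1$ by Kuperberg \cite{Ku08}. Mahler's conjecture is the statement that $\kappa_r=1$. It was proved by Mahler for $r=1$, and by Iriyeh and Shibata \cite{IS20} for $r=2$.

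\begin{thm}\label{thm1}
For every $r\ge1$ there is $c(r)>0$ with the following property. Let $0<\epsilon\le1$, and let $f:X\to Z$ be a contraction of relative dimension $r$, with $\dim Z>0$ and generic fiber $F$. Assume that $X$ is $\epsilon$-lc and $-K_X$ is ample over $Z$. Put
\[
\delta=c(r)\,\frac{\epsilon^{r+1}}{\vol(-K_F)}.
\]
Then
\begin{enumerate}
\item $Z$ is $\delta$-lc, provided that it is $\Q$-Gorenstein;
\item over a codimension one point of $Z$, every component of the fiber has multiplicity at most $1/\delta$.
\end{enumerate}
If $f$ is toric, $c(r)$ can be replaced by $\kappa_r$. If $f$ is a $\Q$-factorial toric Mori fiber space, it can be replaced by $1$.
\end{thm}

\begin{rem}
(1) Theorem \ref{thm1} and \eqref{bdy} recover the order $\epsilon^{2^r}$ of \eqref{chen} for all Fano contractions. They also show that this order is reached only if $\vol(-K_F)$ is within a constant factor of its maximum.

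(2) The number $\epsilon^{r+1}/\vol(-K_F)$ is attained exactly, in both assertions, by the toric Mori fiber spaces of the next example. Its fibers are of the Sylvester type studied in \cite{A16,Zo24}. Its lattices are the classical triangular critical lattices of the cube.
\end{rem}

\begin{exa}\label{exa}
Let $q,n$ be positive integers with $q\mid n$. Put $u_1=q$ and $u_{i+1}=u_i(u_i+1)$, so that $\sum_{j<i}1/(u_j+1)+1/u_i=1/q$. Define linear forms on $\Z^r$ and weights by
\begin{align*}
L_i&=-y_i/q, & \beta_i&=q/(u_i+1)\qquad(i<r),\\
L_r,\,L_{r+1}&=\frac{u_r}q\Big(\sum_{j<r}\frac{y_j}{u_j+1}\pm y_r\Big), & \beta_r&=\beta_{r+1}=q/(2u_r).
\end{align*}
Then $\sum\beta_i=1$, $\sum\beta_iL_i=0$ and $\beta_i\ge\sum_{j>i}\beta_j$. Let $e=\sum_{j<r}e_j$. The vertices of the simplex $\{\max L_i\le1\}$ are the primitive vectors $(u_i+1)e_i-qe$ for $i<r$, and $\pm e_r-qe$. They define a toric Fano variety $F$. It is $\frac1q$-lc because every $qL_i$ is integral, and
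\[
\vol(-K_F)=|\det(L_1,\dots,L_r)|/\beta_{r+1}=2u_r^2/q^{r+1}.
\]

Let $k$ be the last coordinate of $\Z^r\times\Z$. We define forms $\tilde L_i=L_i+g_ik$ one after another. Let $N_i$ be the sublattice on which $\tilde L_1,\dots,\tilde L_{i-1}$ vanish. Comparing ranks shows that $k$ is not identically zero on $N_i$. Take $b_i\in N_i$ with the least positive value of $k$, and choose $g_i\in\Q$ so that $n\tilde L_i(b_i)=1$. Then $n\tilde L_i(N_i)=\Z$, and hence $|\det(\tilde L_1,\dots,\tilde L_{r+1})|=n^{-r-1}$.

All the $\tilde L_i$ take the value $1$ at the lattice point
\[
p=(e_r-qe)+(2u_r/q)\,n\,b_{r+1}.
\]
A prime dividing $p$ would divide $n\tilde L_1(p)=n$, and hence $e_r-qe$. So $p$ is primitive. We have $\sum\beta_i\tilde L_i=k/k(p)$, so the value of the determinant gives
\[
k(p)=n^{r+1}\vol(-K_F).
\]
Joining $p$ to the cones of $F$ defines a toric Mori fiber space $X\to\mathbb A^1$. Its log discrepancy function is $\max\tilde L_i$, and its central fiber has multiplicity $k(p)$.

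We check that $X$ is $\frac1n$-lc. At a lattice point with $k>0$, let $\tilde L_i$ be the first form that does not vanish. Then $n\tilde L_i$ is an integer. If it is negative, then $\sum_{j>i}\beta_jn\tilde L_j>\beta_i$, so $n\tilde L_j>1$ for some $j$. In either case $\max\tilde L_j\ge1/n$.

Finally, add one more coordinate and replace $p$ by the two vectors $(p,\pm1)$. We obtain a $\frac1n$-lc toric Mori fiber space with fiber $F$ over the affine toric surface with rays $(k(p),\pm1)$. This surface has minimal log discrepancy $1/k(p)$.
\end{exa}

Theorem \ref{thm1} comes from a local statement in the setting of Shokurov's conjecture. Let $(X,B)$ be a pair with $K_X+B\sim_\R0/Z$. Adjunction gives a generalized pair $(Z,B_Z,\bM)$; see \S\ref{adj}. For a point $z\in Z$, we write $\mld(X/Z\ni z,B)$ for the infimum of the log discrepancies of the divisors over $X$ whose image in $Z$ is $\overline z$.

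\begin{thm}\label{thm2}
For every $r\ge1$ and $0<\theta<1$ there is $\rho=\rho(r,\theta)>0$ with the following property. Assume that
\begin{itemize}
\item $f:X\to Z$ is a contraction of relative dimension $r$, and $z\in Z$ is a point of codimension $\ge1$;
\item $(X,B)$ is a pair with $K_X+B\sim_\R0/Z$ and $\mld(X/Z\ni z,B)\ge\epsilon>0$;
\item the generic fiber $F$ is of Fano type, and its anticanonical model is $\eta$-lc, where $0<\eta\le1$.
\end{itemize}
Then
\[
\mld(Z\ni z,B_Z,\bM)\ \ge\ \kappa_r\,\frac{\min\{(1-\theta)\epsilon,\ \rho\eta\}^{r+1}}{\vol(-K_F)}.
\]
\end{thm}

The anticanonical model is $\eta$-lc if $F$ is an $\eta$-lc Fano variety, or if $(X,B)$ is $\eta$-lc over the generic point of $Z$.

As $\epsilon/\eta\to0$, the bound becomes $(\kappa_r-o(1))\epsilon^{r+1}/\vol(-K_F)$. By Example \ref{exa}, no constant larger than $1$ is possible here. So the constant is optimal whenever $\kappa_r=1$, and in particular for del Pezzo fibrations.

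We can also separate the effect of the generic fiber from that of the special fiber.

\begin{cor}\label{cor}
In the setting of Theorem \ref{thm2}, assume $\epsilon\le\eta$. Then
\[
\mld(Z\ni z,B_Z,\bM)\ge c'(r)\,\epsilon^{r+1}\eta^{2^r-r-1}
\]
for some $c'(r)>0$. For all $0<\epsilon\le\eta\le1$, this is optimal up to a factor depending only on $r$.
\end{cor}

The method does not need the Fano type assumption. For log Calabi--Yau fibrations it gives an explicit bound; compare the qualitative result \cite[Theorem 1.8]{Bi23b}.

\begin{thm}\label{thm3}
Keep the first two assumptions of Theorem \ref{thm2}, with $\epsilon\le1$, and assume that $(X,B)$ is klt over the generic point of $Z$. Let $N$ be an integral Weil divisor on the generic fiber such that $|N|$ defines a generically finite map. Then
\[
\mld(Z\ni z,B_Z,\bM)\ \ge\ 2^{-40r^3}\,\frac{\epsilon^{r+1}}{\vol(N)}.
\]
\end{thm}

The exponent $r+1$ is optimal by Example \ref{exa} with $q=1$. The proof of Theorem \ref{thm3} uses no boundedness theorem and no minimal model program.

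\begin{rem}
The constants $c(r)$ and $\rho$ are not explicit, since they involve the constants in two theorems of Birkar. The toric value $\kappa_r$ is not valid in Theorem \ref{thm1} in general. Indeed, take $X=F\times Z$, where $F$ is the terminal Fano threefold $X_{66}\subset\mathbb P(1,5,6,22,33)$ of volume $1/330$. Note also that \cite{Ch23} assumes a bound only on the vertical log discrepancies. When $\eta$ is much smaller than $\epsilon$, the toric bound \eqref{chen} can be better than that of Theorem \ref{thm2}.
\end{rem}

\subsection*{Idea of the proof of Theorem \ref{thm2}}
We may assume that $Z$ is a curve. Let $v$ be a valuation computing the lc threshold $\delta$ of the fiber. If $\delta$ is small, we look for a $\Z$-valued valuation close to a multiple of $v$; it will have small log discrepancy. In the toric case this is Diophantine approximation, as in \cite{AB14}.

In general we refine $v$ to a valuation of maximal rank, and use its Newton--Okounkov body \cite{LM09,KK12} in place of the moment polytope. Minkowski's theorem produces an integral linear form on the value group. The main task is to show that this form comes from a valuation. First, vanishing theorems and the fact that $v$ is an lc place show that the body is not thin (Proposition \ref{coord}). Then sections of bounded degree realize almost all the lattice points of the corresponding multiple of the body. This forces their power series expansions to be supported in a cone generated by short vectors, and our form is non-negative on that cone (Proposition \ref{round}).

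\section{Preliminaries}

We follow the terminology of \cite{KM98}. A contraction is a projective morphism $f:X\to Z$ of normal varieties with $f_*\mathcal O_X=\mathcal O_Z$. The volume of a Weil divisor $N$ on a normal projective variety of dimension $r$ is $\limsup r!\,h^0(jN)/j^r$. Sections of divisors are regarded as rational functions. The \emph{polar divisor} of finitely many functions, or of their linear span, is the smallest effective divisor of which they are all sections.

\subsection{Adjunction and valuations}\label{adj}
A divisorial valuation is one of the form $c\cdot\ord_E$ with $c\in\Q_{>0}$. Its log discrepancy is $c$ times that of $E$.

Let $(X,B)\to Z\ni z$ satisfy the first two assumptions of Theorem \ref{thm2}. Then $(X,B)$ is lc over a neighborhood of $z$ \cite[Lemma 2.8]{HJL22}. The canonical bundle formula gives a generalized pair $(Z,B_Z,\bM)$, with $B_Z\ge0$ and $\bM$ b-nef; see \cite[\S2.4]{Ch23}. Let $D$ be a prime divisor over $Z$ with local equation $t$. By the definition of the discriminant,
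\begin{equation}\label{disc}
a(D,Z,B_Z,\bM)=\inf_E\frac{a(E,X,B)}{\ord_E t},
\end{equation}
where $E$ runs over the divisors over $X$ such that $\ord_E$ restricts to a positive multiple of $\ord_D$. The number $\mld(Z\ni z,B_Z,\bM)$ is the infimum of \eqref{disc} over all $D$ with center $\overline z$.

Let $x_0,\dots,x_r$ be a transcendence basis of a function field. We call a valuation \emph{monomial} in $x_0,\dots,x_r$ if the value of every polynomial in these elements is the least value of its terms. If $\ord_E$ is monomial, then $\bigwedge d\log x_i$ has a simple pole along $E$. Indeed, this holds for toric divisors, and it is preserved by finite pull-back \cite[Proposition 5.20]{KM98}.

\subsection{Anti-pluricanonical systems}
We use two theorems of Birkar.
\begin{enumerate}
\item[(B1)] \cite[Theorem 1.1]{Bi19}. There is $n_0=n_0(r)$ such that every klt Fano variety $V$ of dimension $r$ has a boundary $B^+$ with $(V,B^+)$ lc and $n_0(K_V+B^+)\sim0$.
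\item[(B2)] A special case of \cite[Theorem 1.1]{Bi23a}. Given $r$ and $\gamma>0$, there is an integer $m_1$ with the following property. Let $V$ be a projective $\gamma$-lc variety of dimension $r$. Let $H\ge0$ be a nef and big $\R$-divisor whose non-zero coefficients are at least $\gamma$, with $H-K_V$ pseudo-effective. Then $|\lfloor m_1H\rfloor|$ is birational.
\end{enumerate}

\begin{lem}\label{bir}
Let $F$ be as in Theorem \ref{thm2}. Then $|-n_0K_F|\ne\emptyset$, and $|-mK_F|$ is birational for some multiple $m$ of $n_0$ with $m\le m_2(r)/\eta$.
\end{lem}

\begin{proof}
Both claims can be checked on the anticanonical model $V$ of the geometric generic fiber, which has the same anti-pluricanonical sections. Take $B^+$ as in (B1), and let $\pi:V'\to V$ be a $\Q$-factorial dlt model of $(V,B^+)$.

The positive log discrepancies of this pair are at least $1/n_0$. The center of each lc place meets the smooth locus of $V'$. So $V'$ is $\frac1{n_0}$-lc. The coefficient of an exceptional divisor $E$ in $\pi^*B^+$ is $a(E,V,0)\ge\eta$. Hence (B2) applies to $H=\eta^{-1}\pi^*B^+$ with $\gamma=1/n_0$. Let $m$ be the least multiple of $n_0$ with $m\ge m_1/\eta$.
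\end{proof}

\subsection{Convex bodies}\label{convex}
Let $\Lambda=\Z^{r+1}$ with basis $e_0,\dots,e_r$, and let $\mu_0=ge_0$ for a positive integer $g$. Write $\mu\mapsto\bar\mu\in\R^r$ for the projection along $e_0$. For $P\subset\R^r$, let $|P|$ be $g$ times its Lebesgue measure.

Fix a real linear form $v$ on $\Lambda$ with $v(\mu_0)=1$. Every linear form on $\Lambda$ can be written uniquely as $w=kv+\xi$, where $k=w(\mu_0)$ and $\xi$ is a linear form on $\R^r$. The next lemma is an instance of Mahler's transference argument; compare \cite{ABT16}.

\begin{lem}\label{mink}
Let $P\subset\R^r$ be a convex body and $\delta>0$. Define $\beta>0$ by $\kappa_r\beta^{r+1}=r!\,|P|\,\delta$. Then there is a non-zero integral form $w=kv+\xi$ with $k\ge0$ and
\[
|k\delta-\xi(p)|\le\beta\qquad\text{for all }p\in P.
\]
If $P$ is a simplex, $\kappa_r$ can be replaced by $1$.
\end{lem}

\begin{proof}
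Identify $\R^r$ with $\ker v$. The pyramid $T=\conv(0,\delta\mu_0-P)$ has volume $\delta|P|/(r+1)$. Since $0\in T$, an inequality of Rogers and Shephard \cite{RS58} shows that $Q=\conv(T,-T)$ has volume at most $2^{r+1}\vol(T)$. Hence $\vol(\beta Q^\circ)\ge2^{r+1}$. By Minkowski's theorem, $\beta Q^\circ$ contains a non-zero integral form $w$, and we may change its sign. If $P$ is a simplex, then $Q$ is a cross-polytope, whose volume product is $4^{r+1}/(r+1)!$.
\end{proof}

\subsection{Power series}\label{series}
Give $\Lambda$ a total order compatible with addition. The series $\sum_{\mu\in\Lambda}h_\mu y^\mu$ with coefficients in $\kk$ and well-ordered support form the Hahn field $\kk((y^\Lambda))$. It is henselian for the valuation given by the least exponent.

Let $L$ be a function field of transcendence degree $r+1$, with a valuation $\nu$ that has value group $\Lambda$ and residue field $\kk$. Choose $y_i\in L$ with $\nu(y_i)=e_i$. Then $L$ is a finite immediate extension of $\kk(y_0,\dots,y_r)$. In residue characteristic zero, such an extension lies in the henselization. So $L$ embeds in $\kk((y^\Lambda))$ as a valued field, with $y_i\mapsto y^{e_i}$.

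\section{Proofs of main results}

\subsection{Reduction to a curve}\label{setup}
In Theorems \ref{thm2} and \ref{thm3}, we must bound \eqref{disc} for each divisor $D$ with center $\overline z$. Replace $Z$ by a smooth model containing $D$, shrunk around the generic point of $D$. Take a log resolution $(Y,B_Y)$, crepant to $(X,B)$ and projective over $Z$, on which the fiber $Y_0=\dv(t)$ is also resolved.

Let $E_i$ be the components of $Y_0$, and $b_i$ their coefficients in $B_Y$. The least log discrepancy of a divisor over $D$ is $\min(1-b_i)$, and \eqref{disc} equals $\min\,(1-b_i)/\ord_{E_i}t$. Both numbers depend continuously on $B_Y$. So we may perturb $B_Y$ and then pass to the limit.

In Theorem \ref{thm2}, take a convex combination with a klt log Calabi--Yau boundary on $F$. This makes all the coefficients of $B_Y$ less than $1$. Next, the relation $K_Y+B_Y\sim_\R0$ holds on a rational affine space of divisors supported on that of $B_Y$. So we may assume that $B_Y$ is a $\Q$-divisor.

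Finally, choose a map $Z\to\mathbb A^{\dim Z-1}$ which is generically finite on $D$, and pass to its geometric generic fiber. This enlarges $\kk$ and changes $F$ by a field extension. It preserves the $b_i$ and the multiplicities. We are thus in the following situation.
\begin{itemize}
\item $Z$ is a smooth affine curve, which we shrink freely around the closed point $z=\dv(t)$. We put $K=\kk(Z)$.
\item $F$ is a normal, projective, geometrically integral variety of dimension $r$ over $K$, and $\pi:Y_K\to F$ is a birational morphism.
\item $(Y,B_Y)$ is sub-klt, $K_Y+B_Y\sim_\Q0$, and $B_F:=\pi_*B_Y\ge0$. Here $\pi_*$ discards vertical components.
\item The log discrepancy function $A$ of $(Y,B_Y)$ is at least $\epsilon$ on all $\Z$-valued divisorial valuations over $z$.
\item $N\ge0$ is an integral divisor on $F$ such that $|N|$ is generically finite.
\end{itemize}
We have to bound $\delta=\min A(\ord_E)/\ord_Et$, where $E$ runs over the divisors over $z$. Put
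\[
R_j=H^0(F,jN)\subset\kk(Y),\qquad \cV=\vol(N)/r!.
\]
Dimensions of the spaces $R_j$ are taken over $K$.

We record two facts. First, since $N$ is big, finitely many elements of $\kk(Y)$ can be written as fractions, with a common denominator, of elements of some $R_j$. Second, the elements of $R_j$ that have no pole along a given non-empty set of components of $Y_0$ form a free $\mathcal O_{Z,z}$-module of rank $\dim R_j$. Indeed, $Y\times_Z\operatorname{Spec}\kk[[t]]$ is regular and integral, so each component defines a norm on $R_j\otimes_K\kk((t))$, and all norms on this space are equivalent.

\subsection{Counting sections}

\begin{lem}\label{count}
Let $(S,\Theta)$ be sub-klt, where $S$ is smooth and projective, $\Theta$ is a $\Q$-divisor, and $-(K_S+\Theta)$ is nef and big. Let $M\ge0$ be a divisor and $U\subset H^0(S,M)$ a subspace. Let $d$ be the transcendence degree of $\kk(U)$, and let $a$ be a positive integer. Assume that $U$ contains all monomials of degree at most $a$ in some algebraically independent functions $x_1,\dots,x_d$. Then for every integer $c>d$,
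\[
h^0\Big(S,\Big\lceil\frac caM-\Theta\Big\rceil\Big)\ \ge\ \Big(\frac{c-d}{a+d}\Big)^d\dim U.
\]
\end{lem}

\begin{proof}
If $d=0$, then $U=\kk$, and the constants are sections. Assume $d>0$. We may pass to a higher model, increase $\Theta$ slightly, and decrease $M$. So we may assume that $\Theta$ has simple normal crossing (snc) support, $-(K_S+\Theta)$ is ample, and $U$ generates $\mathcal O_S(M)$.

Let $\phi:S\to T$ be the morphism defined by $U$, onto its image. Let $p\in T$ be a general point and $G$ a component of $\phi^{-1}(p)$. Near $G$ we have $M=0$, the morphism $\phi$ is smooth, and $\Theta$ is relatively snc. After subtracting constants, the $x_i$ are local coordinates at $p$.

Choose a basis $g_j$ of $U$ whose power series have distinct lexicographically least exponents $\gamma_j\in\Z^d_{\ge0}$. The polytope $P=\frac1a\conv(\gamma_j)$ contains the standard simplex, so $[0,1]^d\subset dP$. It follows that $\dim U\le(a+d)^d\vol(P)$, and that $cP$ has at least $(c-d)^d\vol(P)$ interior lattice points. We construct one section for each of these points.

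Put $z_d=x_d$ and $z_i=x_i/x_{i+1}^e$ for $i<d$, where $e$ is larger than all the entries of the $\gamma_j$. In $\kk[[z_1,\dots,z_d]]$, each $g_j$ is $x^{\gamma_j}$ times a unit. Pull back a toric modification of $(T,p)$ containing this chart, and extend it to a projective birational morphism $S'\to S$. We obtain a copy $G'\subset S'$ of $G$, which is cut out transversally by prime divisors $Z_i$ with equations $z_i$ near $G'$.

Let $\Theta'$ and $M'$ be the crepant pull-back of $\Theta$ and the pull-back of $M$. After resolving away from $G'$, the $Z_i$, the exceptional divisors, $\Theta'$ and the $\dv(g_j)$ together have snc support. Choose an exceptional divisor $\Phi\ge0$ with $-\Phi$ ample over $S$. Near $G'$ we have $\Phi=\dv(x^\zeta)$ for some $\zeta\in\Z^d$.

Let $u$ be an interior lattice point of $cP$. Then $u\ge\one=(1,\dots,1)$. For a small rational $\tau>0$, the divisor $H=-(K_{S'}+\Theta'+\tau\Phi)$ is ample, and $u-\tau\zeta=\sum\lambda_j\gamma_j$ with $\lambda_j\in\Q_{\ge0}$ and $\sum\lambda_j=c/a$. Put
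\[
\Xi=\Theta'+\tau\Phi+\sum\lambda_j\dv(g_j),\qquad L=\sum Z_i-\lfloor\Xi\rfloor.
\]
Near $G'$ we have $\Xi=\sum Z_i+\dv(x^{u-\one})+\tilde\Theta$, where $\tilde\Theta$ is the strict transform of $\Theta$. Since $\lfloor\tilde\Theta\rfloor\le0$, the function $x^{u-\one}$ is a section of $L$ near $G'$. It generates $\mathcal O(L)$ at the generic point of $G'$. Moreover
\[
L\sim_\Q K_{S'}+\sum Z_i+\{\Xi\}+H,
\]
and $\{\Xi\}$ contains no $Z_i$. Apply Kawamata--Viehweg vanishing successively on $S'$, $Z_1$, $Z_1\cap Z_2$, and so on. It shows that $H^0(S',L)\to H^0(G',L|_{G'})$ is surjective. Hence there is $h_u\in H^0(S',L)$ such that $h_u/x^{u-\one}$ is a unit at the generic point of $G'$.

The functions $h_u$ have distinct leading monomials, so they are linearly independent. It remains to see that $L\le\lceil\frac caM'-\Theta'\rceil$. Away from the $Z_i$, this follows from $\dv(g_j)\ge-M'$. Along $Z_i$, the left side has coefficient $\le0$ and the right side has coefficient $\ge0$.
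\end{proof}

The next lemma is the usual tie-breaking.

\begin{lem}\label{tie}
After replacing $Y$ by a higher model, there is a $\Q$-divisor $\Theta$ with snc support such that
\begin{itemize}
\item $-(K_Y+\Theta)$ is ample over $Z$, and $\pi_*\Theta\ge-N$;
\item one component $E$ of $\Theta$ has coefficient $1$, and all the others have coefficient less than $1$;
\item $E\subset Y_0$ and $A(\ord_E)=\delta\ord_Et$.
\end{itemize}
\end{lem}

\begin{proof}
On a high model, the polar divisor $M$ of a basis of $R_1$ is free and big over $Z$, and $\pi_*M\le N$. By Kodaira's lemma we may assume that there is a $\Q$-divisor $H\le M$, ample over $Z$, such that $H$, $B_Y$ and $Y_0$ together have snc support. Perturb its coefficients $h_i$ along the components $E_i$ of $Y_0$ so that the ratios $h_i/\ord_{E_i}t$ are distinct. Take $\Theta=B_Y-\tau H+sY_0$, where $\tau>0$ is small and rational, and $s$ is the largest number for which all the coefficients are at most $1$.
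\end{proof}

\begin{lem}\label{hilb}
For $j\ge r+1$ we have $(j-r-1)^r\cV\le\dim R_j\le(j+r)^r\cV$.
\end{lem}

\begin{proof}
Apply Lemma \ref{count} to the geometric generic fiber of $(Y,\Theta)$. Take for $U$ the span of $R_a$, for $M$ its polar divisor, and $c=j-1>r$. Since $\pi_*\lceil\frac caM-\Theta\rceil\le jN$, we get
\[
\frac{\dim R_j}{(j-r-1)^r}\ \ge\ \frac{\dim R_a}{(a+r)^r}.
\]
Letting $a\to\infty$ gives the lower bound, and letting $j\to\infty$ gives the upper bound.
\end{proof}

\subsection{Coordinates of bounded degree}
From now on $E$ is the divisor of Lemma \ref{tie}. Put $e=\ord_Et$ and $v=\ord_E/e$. Thus $v(t)=1$ and $A(v)=\delta$.

\begin{prop}\label{coord}
Let $j_0=(r+1)(10r^2)^r$. There are $x_1,\dots,x_r\in R_{j_0}$ such that the restrictions to $E$ of the functions $x_i^e/t^{\ord_Ex_i}$ are algebraically independent.
\end{prop}

\begin{proof}
Let $Z'\to Z$ be the cover $s^e=t$, with function field $K'$. Let $(Y',\Theta')$ be a crepant log resolution of the base change of $(Y,\Theta)$. Let $E'=E'_1+\dots+E'_l$ be the sum of the divisors over $E$. They are conjugate under the Galois group, and $s$ vanishes to order one along each of them. They are the only lc places of $(Y',\Theta')$, so they are disjoint.

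Let $\cR_j$ be the set of elements of $R_j\otimes_KK'$ with no pole along $E'$. The space $\cR_j/s\cR_j$ has dimension $\dim R_j$ over $\kk$, and it embeds in $\bigoplus_i\kk(E'_i)$. Let $U_j$ be its image in $\kk(E'_1)$, and let $d_j$ be the transcendence degree of $\kk(U_j)$. Then $l\dim U_j\ge\dim R_j$, and $d_j$ is non-decreasing in $j$.

Put $a=10r^2$ and $c=r^2$. Suppose that $d_j=d_{aj}=d<r$ for some $j\ge r+1$. Let $M$ be the polar divisor of a basis of $\cR_{aj}$. It contains no $E'_i$. We may assume that $M$ is free, and that $M$ and $\Theta'$ together have snc support. Put
\[
L=\Big\lceil\frac caM-\Theta'\Big\rceil+E'.
\]
Since $\pi_*\Theta\ge-N$, we have $H^0(Y',L)\subset\cR_{cj+1}$. The divisor $\frac caM-(K_{Y'}+\Theta')$ is nef and big over $Z'$, so $H^1(Y',L-E')=0$. Hence $H^0(Y',L)$ surjects onto $\bigoplus_iH^0(E'_i,L|_{E'_i})$.

The pair $(E'_i,(\Theta'-E')|_{E'_i})$ is sub-klt. The negative of its log canonical divisor is nef and big, being a generically finite pull-back of an ample divisor on $E$. Also $U_{aj}$ contains all monomials of degree at most $a$ in elements of $U_j$. So Lemma \ref{count} applies on each $E'_i$, and
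\[
\dim R_{cj+1}\ge l\Big(\frac{c-d}{a+d}\Big)^d\dim U_{aj}\ge\Big(\frac{c-d}{a+d}\Big)^d\dim R_{aj}.
\]
By Lemma \ref{hilb}, $\dim R_{cj+1}\le(c+1)^rj^r\cV$ and $\dim R_{aj}\ge(a-1)^rj^r\cV$. Therefore
\[
\frac92\le\Big(\frac{a-1}{c+1}\Big)^{r-d}\le\Big(1+\frac{d+1}{a-1}\Big)^d\Big(1+\frac{d+1}{c-d}\Big)^d\le\exp\Big(\frac19+1\Big)<4,
\]
a contradiction. It follows that $d_{j_0}=r$.

The module $\cR_{j_0}$ is stable under the Galois group. So it is generated by eigenvectors, which have the form $s^{-n}x$ with $x\in R_{j_0}$. We can choose $r$ of them with algebraically independent restrictions to $E'_1$. For these we have $n=\ord_Ex$, and their $e$-th powers are the required functions.
\end{proof}

\subsection{Rounding the valuation}\label{rounding}
In this subsection we replace $N$ by $j_0N$. Thus $x_1,\dots,x_r\in R_1$. Lemma \ref{hilb} holds for the new $N$ as well.

Take a lexicographic monomial valuation in the $r$ independent functions on $E$ given by Proposition \ref{coord}. Extend it to $\kk(E)$, and compose it with $v$. We get a valuation $\nu$ of $\kk(Y)$ with residue field $\kk$ and value group $\Lambda\cong\Z^{r+1}$. The elements $\mu_0=\nu(t)$ and $\mu_i=\nu(x_i)$ are linearly independent. We regard $v$ as an order-preserving linear form on $\Lambda$. In particular, the multiples of $\mu_0$ are cofinal in $\Lambda$, and $v$ is monomial in $t,x_1,\dots,x_r$.

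By the Hermite normal form, $\Lambda$ has a basis $e_i=\sum_{j\le i}\lambda_{ij}\mu_j$ with $0\le\lambda_{ij}\le1$. We use the notation of \S\ref{convex} for this basis. For $P\subset\R^r$, let $[P]$ be the set of elements of $\Lambda/\Z\mu_0$ whose projection lies in $P$.

Let $\nu'$ be any valuation of $\kk(Y)$ with value group $\Lambda$, possibly ordered differently, such that $\nu'(K^*)=\Z\mu_0$. Let $\Gamma_j(\nu')$ be the image of $R_j\setminus\{0\}$ in $\Lambda/\Z\mu_0$. Let $\Delta(\nu')\subset\R^r$ be the closed convex hull of the points $\bar\gamma/j$, where $\gamma\in\Gamma_j(\nu')$ and $j\ge1$. For $\nu'=\nu$ we write $\Gamma_j$ and $\Delta$. The next lemma is the standard volume formula \cite{LM09,KK12} in our setting.

\begin{lem}\label{body}
We have $|\Delta(\nu')|\le\cV$. Moreover $\#\Gamma_j=\dim R_j$, and $\Delta$ is a convex body with $|\Delta|=\cV$. If $a\ge r^2$ and $P$ is a translate of $a\Delta$, then
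\begin{equation}\label{points}
(a-r^2)^r\cV\le\#[P]\le(a+r^2)^r\cV.
\end{equation}
\end{lem}

\begin{proof}
Functions with distinct values modulo $\mu_0$ are linearly independent over $K$. So $\#\Gamma_j(\nu')\le\dim R_j$.

Fix $j$, and let $P_j$ be the convex hull of the projection of $\Gamma_j(\nu')$. Rounding down the coefficients of a convex combination, we can write every element of $[nP_j]$ as a sum of at most $n$ elements of $\Gamma_j(\nu')$ and one element of a finite set $T$ independent of $n$. A common denominator gives $\gamma$ and $j_1$ with $T+\gamma\subset\Gamma_{j_1}(\nu')$. So $\#[nP_j]\le\dim R_{nj+j_1}$. Letting $n\to\infty$, we get $|P_j/j|\le\cV$. The sets $P_j/j$ form a directed family, so $|\Delta(\nu')|\le\cV$.

Let $\cR=\{h\in R_j\mid v(h)\ge0\}$. The valuation $\nu$ filters $\cR/t\cR$ with one-dimensional quotients, indexed by $\Gamma_j$. Hence $\#\Gamma_j=\dim R_j$.

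Since $0,\bar\mu_1,\dots,\bar\mu_r\in\Delta$, we have $[0,1]^r\subset r^2\Delta$. So $\Delta$ is a convex body, and comparison with unit cubes gives \eqref{points} with $|\Delta|$ in place of $\cV$. Finally, $\Gamma_j\subset[j\Delta]$ gives $\cV\le|\Delta|$.
\end{proof}

For a linear form $\xi$ on $\R^r$, put $\|\xi\|=\max_\Delta\xi-\min_\Delta\xi$.

\begin{prop}\label{round}
Let $0<\theta\le1$ and $\zeta=(\theta/2)^r/(4r)$. Let $n\ge100r^3(4r/\zeta)^r$ be an even integer, and put $C=8rn$. Let $w=kv+\xi$ be a non-zero integral form on $\Lambda$ with $k\ge0$ and $\|\xi\|<1/C$. Then $k>0$, and there is a $\Z$-valued divisorial valuation $v_w$ of $\kk(Y)$ over $z$ such that
\begin{enumerate}
\item $v_w$ is monomial in $t,x_1,\dots,x_r$;
\item $v_w(h)=w(\nu(h))$ for $0\ne h\in R_{2n}$;
\item $v_w(h)\ge kv(h)+j\,(\min_\Delta\xi-\theta\|\xi\|)$ for all $j\ge1$ and $0\ne h\in R_j$.
\end{enumerate}
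\end{prop}

\begin{proof}
If $k=0$, then each $w(\mu_i)$ is an integer of absolute value less than $1$, so $w=0$. Thus $k>0$. Note that $\zeta\le1/(8r)$ and $n\zeta\ge400r^4$.

Let $o$ be the centroid of $\Delta$. We use the classical inclusion $o-\Delta\subset r(\Delta-o)$. Put
\[
\Delta_0=o+(1-\zeta)(\Delta-o),\qquad\Omega=n\Delta_0,\qquad I=\{a\in\Lambda\mid\bar a\in\Omega\}.
\]

\emph{Step 1. We have $[\Omega]\subset\Gamma_n$.}
By Lemmas \ref{hilb} and \ref{body}, the number of elements of $[\frac n2\Delta]$ outside $\Gamma_{n/2}$ is at most
\[
\big((n/2+r^2)^r-(n/2-r-1)^r\big)\cV\le3r^3n^{r-1}\cV.
\]
Let $u\in[\Omega]$, and put $P=\bar u/2+\frac{n\zeta}{2r}(\Delta-o)$. Both $P$ and $\bar u-P$ lie in $\frac n2\Delta$. By \eqref{points},
\[
\#[P]\ge\Big(\frac{n\zeta}{4r}\Big)^r\cV\ge100r^3n^{r-1}\cV.
\]
So there is $\gamma\in[P]$ such that $\gamma$ and $u-\gamma$ both lie in $\Gamma_{n/2}$. Hence $u\in\Gamma_n$.

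For each $a\in I$, choose $s_a\in R_n$ with $\nu(s_a)=a$, in such a way that $s_{a+\mu_0}=ts_a$.

\medskip
\emph{Step 2. We express other functions in terms of the $s_a$.}
Let $J\ge1$. For each class modulo $\mu_0$ that is the value of a product of $J$ of the $s_a$, choose one such product. Let $W_J\subset R_{Jn}$ be the $K$-span of the chosen products.

There is a translate $\Omega'$ of $((1-\zeta)n-2r^2)\Delta$ with $\Omega'+[-1,1]^r\subset\Omega$. If $u\in\Lambda$ and $\bar u\in J\Omega'$, then $u$ is the sum of the $J$ elements $\lfloor iu/J\rfloor-\lfloor(i-1)u/J\rfloor$ of $I$. Here the rounding is coordinatewise. By \eqref{points},
\[
\dim W_J\ge J^r\big((1-\zeta)n-3r^2\big)^r\cV\ge\Big(1-\fr{1}{7r}\Big)^r(Jn)^r\cV\ge\frac67(Jn)^r\cV.
\]
If $2\dim W_J>\dim R_{Jn+j}$, then $hW_J\cap W_J\ne0$ for every non-zero $h\in R_j$. Thus $h$ is a quotient of two elements of $W_J$. For fixed $j$, this applies to all large $J$, so $K$ and the $s_a$ generate the field $\kk(Y)$. It also applies to $j=2n$ and $J=8r$, because then
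\[
\dim R_{(J+2)n}\le((J+3)n)^r\cV<\tfrac32(Jn)^r\cV.
\]

\emph{Step 3. We control the supports of the expansions.}
Choose $b\in\Lambda$ with $\bar b+[-3,3]^r\subset\Omega$. Put $\sigma_a=s_a/s_b$. Embed $\kk(Y)$ in the Hahn field as in \S\ref{series}, using $y_i=\sigma_{b+e_i}$.

Let $\cC\subset\Lambda$ be the monoid generated by the positive elements $\mu$ with $\bar\mu\in C(\Delta-\Delta)$. It contains $\mu_0$. It is finitely generated, because these elements form finitely many sets of the shape $\mu+\Z_{\ge0}\mu_0$. Call a non-zero series $h$ \emph{tame} if its support lies in $\nu(h)+\cC$. We claim that all non-zero elements of $K$ and of $R_{2n}$ are tame.

Let $\mu$ be either a positive element of $\Lambda\setminus\cC$, or $\infty$. Let $\cT_\mu$ be the set of series
\[
h=\alpha y^{\nu(h)}\Big(1+\sum_{\gamma>0}h_\gamma y^\gamma\Big),\qquad\alpha\in\kk^*,
\]
such that $h_\gamma=0$ whenever $\gamma<\mu$ and $\gamma\notin\cC$. This is a multiplicative group, and $\cT_\infty$ is the group of tame series. For finite $\mu$, the map $\chi(h)=h_\mu$ is a homomorphism $\cT_\mu\to(\kk,+)$, since $\mu$ is not a sum of two elements of $\cC$. The following is immediate from the definitions.
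\begin{itemize}
\item[$(*)$] Let $h^{(0)},\dots,h^{(l)}\in\cT_\mu$ satisfy $\nu(h^{(i)})-\nu(h^{(0)})\in\cC\setminus\{0\}$ for $i>0$. Then $\sum h^{(i)}\in\cT_\mu$. For finite $\mu$, we have $\chi(\sum h^{(i)})=\chi(h^{(0)})$.
\end{itemize}

Suppose that all the $\sigma_a$ lie in $\cT_\mu$. Then so does $t=\sigma_{b+\mu_0}$. Applying $(*)$ to long truncations of Laurent series in $t$, we get $K^*\subset\cT_\mu$. For $J=8r$, a non-zero element of $s_b^{-J}W_J$ is a sum of elements of $\cT_\mu$ with distinct values. The differences of these values project to $Jn(\Delta-\Delta)=C(\Delta-\Delta)$. So the sum lies in $\cT_\mu$, by $(*)$. Step 2 now gives
\begin{equation}\label{closed}
R_{2n}\setminus\{0\}\subset\cT_\mu.
\end{equation}
Hence it suffices to show that the $\sigma_a$ are tame.

Assume they are not all tame. Up to powers of $t$ there are finitely many of them. So there is a finite $\mu$ such that all the $\sigma_a$ lie in $\cT_\mu$, while the numbers $\chi_a=\chi(\sigma_a)$ are not all zero.

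Let $a_1+a_2=a_3+a_4$ with $a_i\in I$. Then $s_{a_1}s_{a_2}=\alpha s_{a_3}s_{a_4}+h$, where $\alpha\in\kk^*$, and $h\in R_{2n}$ is zero or has larger value. By \eqref{closed} and $(*)$,
\begin{equation}\label{freiman}
\chi_{a_1}+\chi_{a_2}=\chi_{a_3}+\chi_{a_4}.
\end{equation}
Our choice of the $y_i$ gives $\chi_b=\chi_{b+e_i}=0$. So $\chi_{a+e_i}=\chi_a$ whenever $a,a+e_i\in I$.

If $\bar a+[-1,1]^r\subset\Omega$, then rounding the segment from $b$ to $a$ gives a path in $I$ with steps $\pm e_i$. So $\chi_a=0$. For an arbitrary $a\in I$, the points $\lfloor(a+b)/2\rfloor$ and $\lceil(a+b)/2\rceil$ are of this kind. Hence $\chi_a=0$ by \eqref{freiman}. This contradiction proves the claim.

\medskip
\emph{Step 4. We construct the valuation.}
For a generator $\mu$ of $\cC$ we have $w(\mu)=kv(\mu)+\xi(\bar\mu)>-1$. Since $w$ is integral, $w\ge0$ on $\cC$. Hence $w_\lambda=kv+\lambda\xi$ is non-negative on $\cC$ for all $\lambda\in[0,1]$.

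Let $\cA$ be the ring of series supported in finitely many translates of $\cC$. Its fraction field contains $\kk(Y)$, by Steps 2 and 3. Let $0\ne h\in\cA$. By Dickson's lemma, there is a finite subset $S_h$ of the support of $h$ such that this support lies in $S_h+\cC$.

Order $\Lambda$ first by $w_\lambda$, and then by the original order. In this new order, the support of $h$ has a least element $\nu_\lambda(h)$, which lies in $S_h$. The map $\nu_\lambda$ is a valuation of $\cA$, and so it defines a valuation of $\kk(Y)$. It agrees with $\nu$ on tame elements. In particular, its value group is $\Lambda$, and $\nu_\lambda(K^*)=\Z\mu_0$.

Put $v_w=w\circ\nu_1$. This is a $\Z$-valued valuation satisfying (2), and it restricts to $k\ord_z$ on $K$. It satisfies (1), because the $\nu_1$-values of $t,x_1,\dots,x_r$ are linearly independent. It is divisorial, as it extends a monomial valuation with integral weights to a finite field extension.

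\medskip
\emph{Step 5. We prove (3).}
By Step 2, $\Delta(\nu_\lambda)$ contains a translate of $(1-\zeta')\Delta$ lying in $\Delta$, where $\zeta'=\zeta+2r^2/n\le\frac43\zeta$. Indeed, the products of the $s_a$ are tame, and their values cover $[J\Omega']$ for every $J$. Call this translate $\Delta_1$.

Let $p\in\Delta(\nu_\lambda)$ and suppose that $\xi(p)=\min_{\Delta_1}\xi-s$ with $s>0$. Consider the image of $\Delta_1$ under the homothety with center $p$ and ratio $s/(s+\|\xi\|)$. It lies in $\Delta(\nu_\lambda)$ and misses the interior of $\Delta_1$. Since $|\Delta(\nu_\lambda)|\le|\Delta|$ by Lemma \ref{body},
\[
\Big(\frac s{s+\|\xi\|}\Big)^r\le(1-\zeta')^{-r}-1\le2r\zeta'\le(\theta/2)^r.
\]
So $s\le\theta\|\xi\|$. Therefore $\xi\ge\min_\Delta\xi-\theta\|\xi\|$ on $\Delta(\nu_\lambda)$.

Let $0\ne h\in R_j$. The function $\lambda\mapsto w_\lambda(\nu_\lambda(h))$ is a difference of two minima of finitely many affine functions. Its values at $0$ and $1$ are $kv(h)$ and $v_w(h)$. Outside a finite set, its slope is the value of $\xi$ at $\overline{\nu_\lambda(h)}\in j\Delta(\nu_\lambda)$. Integrating the slope gives (3).
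\end{proof}

\subsection{Conclusion}
Represent $K_Y$ and $K_F$ by the form $d\log t\wedge d\log x_1\wedge\dots\wedge d\log x_r$. On $F$, its poles are simple and lie among the zeros and poles of the $x_i$. So, with $N$ as in \S\ref{rounding},
\begin{equation}\label{poles}
K_F+\dv(x_1\cdots x_r)+(r+1)N\ge0.
\end{equation}
Write $\ell(K_Y+B_Y)=\dv(\varphi)$, with $\ell$ sufficiently divisible. By \S\ref{adj}, every divisorial valuation $v'$ that is monomial in $t,x_1,\dots,x_r$ satisfies $A(v')=-v'(\varphi)/\ell$. So the valuation of Proposition \ref{round} satisfies
\begin{equation}\label{A}
\epsilon\le A(v_w)=k\delta-\frac1\ell\big(v_w(\varphi)-kv(\varphi)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{bir}, we can choose $N_0\in|-n_0K_F|$ and take for $N$ a multiple of $N_0$. After the replacement made in \S\ref{rounding}, we have $N=(m/n_0)N_0$ with $m\le j_0m_2/\eta$.

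Write $N_0=-n_0K_F+\dv(\psi)$ on $F$. By \eqref{poles}, $\psi(x_1\cdots x_r)^{n_0}\in R_{n_0(r+1)}$. The function $h=\varphi/\psi^{\ell/n_0}$ has divisor $\ell B_F-(\ell/m)N$ on $F$, so $h\in R_{\ell/m}$.

Take $n$ and $C$ as in Proposition \ref{round}, with $2n\ge n_0(r+1)$. They depend only on $r$ and $\theta$. Put $\rho=1/(2Cj_0m_2)$ and
\[
P=\frac1m\Delta+\frac1{n_0}\overline{\nu(\psi)}.
\]
By Lemma \ref{body}, $r!\,|P|=\vol(-K_F)$. Let $\beta$ and $w=kv+\xi$ be given by Lemma \ref{mink}. Then
\[
\delta=\frac{\kappa_r\beta^{r+1}}{\vol(-K_F)},\qquad\|\xi\|\le2m\beta.
\]
If $\beta\ge\rho\eta$, we are done. Otherwise $\|\xi\|<1/C$, and Proposition \ref{round} applies. Part (2) gives $v_w(\psi)=w(\nu(\psi))$. Applying part (3) to $h$, we obtain from \eqref{A}
\[
\epsilon\le k\delta-\min_P\xi+\frac\theta m\|\xi\|\le(1+2\theta)\beta.
\]
So $\beta\ge(1-2\theta)\epsilon$. It remains to replace $\theta$ by $\theta/2$.
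\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We may assume that the given divisor $N$ is effective. Apply \S\ref{rounding} to $j_0N$, with $\theta=1$ and $n=100r^3(16r^22^r)^r$. Then $2C\le2^{16r^2}$ and $j_0\le2^{5r^2}$. Lemma \ref{mink} with $P=\Delta$, which contains $0$, gives $w=kv+\xi$ such that
\[
\delta=\frac{\kappa_r\beta^{r+1}}{j_0^r\vol(N)},\qquad k\delta\le\beta,\qquad\|\xi\|\le2\beta.
\]
Suppose that $\beta<1/(2C)$, so that Proposition \ref{round} applies. By \eqref{poles} we have $\varphi(x_1\cdots x_r)^\ell\in R_{(r+1)\ell}$. So \eqref{A} gives
\[
\epsilon\le k\delta+(r+1)\big(\|\xi\|-\min_\Delta\xi\big)+r\max_\Delta\xi\le(4r+5)\beta.
\]
Hence $\beta\ge\epsilon/(2C)$ in all cases. The theorem follows, because $\kappa_r^{-1}(2C)^{r+1}j_0^r\le2^{40r^3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The bound follows from Theorem \ref{thm2} and from \eqref{bdy}, applied to the anticanonical model of $F$. For optimality, use Example \ref{exa} with $q=\lfloor1/\eta\rfloor$, and with $n$ the largest multiple of $q$ not exceeding $1/\epsilon$. Take a general $B\sim_\Q-K_X$. The central fiber has multiplicity at least $2n^{r+1}q^{2^r-r-1}$, while $n\ge1/(2\epsilon)$ and $q\ge1/(2\eta)$.
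\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume that $Z$ is affine. Let $\ell B$ be a general member of the very ample system $|-\ell K_X|$, with $\ell$ sufficiently divisible. Then $\mld(X/Z\ni z,B)\ge\epsilon$ for every point $z$ of codimension $\ge1$. Apply Theorem \ref{thm2} with $\eta=\epsilon$ and $\theta=1/2$. It shows that \eqref{disc} is at least $\delta$ for every $D$, where $c(r)=\kappa_r\min\{1/2,\rho\}^{r+1}$. This gives (2). It also gives (1), since $a(D,Z,0)\ge a(D,Z,B_Z,\bM)$.

Now let $f$ be toric. The log discrepancy function $A$ of $X$ is convex on the support of its fan. Let $D$ be a toric prime divisor over $Z$, with primitive vector $d$. Consider the lattice of rank $r+1$ formed by the vectors lying over $kd$, for $k\in\Z$. Let $\delta_D$ be the minimum of $A$ on the real hyperplane $k=1$, and let $v$ be a point where it is attained.

On the hyperplane $k=0$ we have $A(\xi)=-\min_P\xi$, where $P$ is the anticanonical polytope of $F$. Lemma \ref{mink} gives a non-zero lattice vector $w=kv+\xi$ with $k\ge0$ and
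\[
\epsilon\le A(w)\le k\delta_D-\min_P\xi\le\beta,\qquad\kappa_r\beta^{r+1}=\delta_D\vol(-K_F).
\]
So $\delta_D\ge\delta:=\kappa_r\epsilon^{r+1}/\vol(-K_F)$. Applied to the trivial family with the same general fiber, this shows that $\delta\le1$. It is therefore enough to check (1) and (2) for toric divisors $D$.

If $D$ lies on $Z$, then each divisor of $X$ dominating it has $A=1$, and hence multiplicity at most $1/\delta_D$. Every ray generator of $Z$ has a real lift with $A\le1$. So convexity gives $a(D,Z,0)\ge\delta_D$ when $Z$ is $\Q$-Gorenstein.

Finally, for a $\Q$-factorial toric Mori fiber space, $P$ is a simplex. So $\kappa_r$ can be replaced by $1$.
\end{proof}

\end{document}
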